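\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title{Almost every orbit escapes in the collinear three-body problem with a dominant end mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the collinear three-body problem at negative energy, with masses $m_1\gg m_2>m_3$ in this order on the line. We prove that almost every orbit escapes to infinity in both directions of time, and that the non-wandering set is nowhere dense. Kolmogorov's conjecture on oscillatory motions and Herman's question thus have a positive answer in the collinear problem for an open set of masses. We also find all the orbits that escape in neither direction: there is exactly one for each bi-infinite sequence of positive integers, and the periodic ones are hyperbolic. The condition $m_2>m_3$ cannot be removed.
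\end{abstract}

\section{Introduction}

Three bodies $q_1\le q_2\le q_3$ moving on a line under Newton's law have the Hamiltonian
\[
H=\sum_{i=1}^3\frac{p_i^2}{2m_i}-\sum_{i<j}\frac{m_im_j}{q_j-q_i}.
\]
Once the centre of mass is fixed, a linear change of variables turns this into a planar system with a homogeneous potential $r^{-1}U(\theta)$ of degree $-1$. It is one of the examples that motivate the integrability conditions of Combot and Koutschan \cite{CK}. Conditions of this kind \cite{Yo,MR,CK,Co} use the variational equations along a homothetic orbit to exclude meromorphic first integrals. They leave open what the real orbits do. A non-integrable system may still have invariant tori filling a set of positive measure, and the measure of its chaotic orbits is usually unknown.

For the three-body problem, two classical questions make this precise. Kolmogorov conjectured that oscillatory motions have measure zero (see \cite{Al}). Herman \cite{He} asked whether the non-wandering set is nowhere dense in every energy level. We answer both in the collinear problem for an open set of masses. To do so we control the variational equations of orders $1$ and $2$ along all non-escaping orbits at once. We first fix the vocabulary.

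\begin{defi}
A collision $q_1=q_2<q_3$ is \emph{inner}, and a collision $q_1<q_2=q_3$ is \emph{outer}. Orbits are continued through both by Levi-Civita's regularization, that is, by an elastic bounce. Each energy level is then a connected analytic manifold of dimension $3$, and null sets refer to its Liouville measure.
\end{defi}

\begin{defi}
An orbit defined for all $t\ge0$ \emph{escapes} as $t\to+\infty$ if $q_3-q_1\to\infty$. It is \emph{bounded} if $q_3-q_1$ is bounded, and \emph{oscillatory} if it is neither escaping nor bounded. The same words are used for $t\to-\infty$. An orbit is \emph{trapped} if it is defined for all $t\in\mathbb R$ and escapes in neither direction.
\end{defi}

We will use the following classical result.

\begin{thm}[Sundman \cite{Su}, McGehee \cite{Mc}]\label{thm:triple}
An orbit that is not defined for all $t\ge0$ ends in a triple collision. Such orbits form a null subset of each energy level.
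\end{thm}

\section{Main Results}

\begin{thm}\label{thm:escape}
Let $I\subset(0,1)$ be compact. There is $\eps_0>0$ such that, if
\begin{equation}\label{masses}
m_3/m_2\in I\qquad\text{and}\qquad m_2/m_1<\eps_0,
\end{equation}
then on every negative energy level:
\begin{enumerate}
\item almost every orbit escapes both as $t\to+\infty$ and as $t\to-\infty$; in particular, the bounded and the oscillatory orbits form a null set;
\item the non-wandering set is nowhere dense.
\end{enumerate}
\end{thm}

The exceptional orbits can be listed. A trapped orbit has infinitely many outer collisions in both directions of time. Mark one of them and number them by $k\in\mathbb Z$. Let $n_k$ be the number of inner collisions between the outer collisions $k$ and $k+1$.

\begin{thm}\label{thm:coding}
Assume \eqref{masses} and fix a negative energy. The sequence $(n_k)$ defines a bijection from the set of marked trapped orbits onto $\{1,2,3,\dots\}^{\mathbb Z}$. The orbit is bounded as $t\to\pm\infty$ if $(n_k)_{\pm k\ge0}$ is bounded, and oscillatory otherwise. Every periodic orbit is hyperbolic.
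\end{thm}

\begin{cor}\label{cor}
Under \eqref{masses}, every real analytic first integral on a negative energy level is constant.
\end{cor}

The behaviour changes as soon as the last body is heavier than the middle one.

\begin{thm}\label{thm:sharp}
There is $\kappa_1>1$ with the following property. Let $J\subset(1,\kappa_1)$ be a compact interval and let $m_2/m_1$ be small enough. Then for almost every $m_3/m_2\in J$, each negative energy level contains a non-empty open set of bounded orbits.
\end{thm}

Oscillatory motions were found by Sitnikov \cite{Si}, and were coded by sequences by Alekseev and Moser \cite{Al,Mo}. For the collinear problem, see Saari and Xia \cite{SX} and the topological study of Meyer and Wang \cite{MW}. These results construct orbits with prescribed behaviour, but do not bound the measure of the set of all oscillatory orbits. The orbit with $n_k=1$ for all $k$ is of the kind found by Schubart \cite{Sc}. Hietarinta and Mikkola \cite{HM} computed numerically how its stability depends on the masses. We know of no earlier three-body problem with positive masses in which oscillatory motions are shown both to exist and to have measure zero.

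The source of hyperbolicity is due to Wojtkowski \cite{W1,W2}. He showed that hard balls falling on a vertical line have non-zero Lyapunov exponents when their masses decrease with height. As $m_1\to\infty$, bodies $2$ and $3$ behave like two such balls in the field of body $1$, and the form $\sigma\,\delta e$ of Section~\ref{sec:var} is his quadratic form in this setting. The limit is singular, however. Bodies $2$ and $3$ may bind to each other, the three bodies may pass arbitrarily close to triple collision, and body $3$ may go arbitrarily far and come back. The proof has two parts.
\begin{enumerate}
\item In Sections~\ref{sec:limit} and \ref{sec:bound} we show that trapped orbits avoid the first two situations. This uses the homogeneity of the potential and the inequality $m_2>m_3$.
\item In Sections~\ref{sec:var} to \ref{sec:second} we prove hyperbolicity and bounded distortion, uniformly up to infinity. We use an increasing quadratic form in the manner of Lewowicz \cite{Le}. The passage from distortion to measure zero follows the classical idea for compact hyperbolic sets \cite{BR}.
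\end{enumerate}

\section{The Limit Problem}\label{sec:limit}

Let $m_1=1$, $m_2=\eps$, $m_3=\kappa\eps$ and $M=1+\eps+\kappa\eps$. We use the Jacobi variables
\[
x=q_2-q_1,\qquad R=q_3-\frac{q_1+\eps q_2}{1+\eps},\qquad P=\dot R .
\]
The other two distances are $r_{13}=R+\frac{\eps x}{1+\eps}$ and $r_{23}=R-\frac{x}{1+\eps}$. The equations of motion are
\begin{equation}\label{motion}
\ddot x=-\frac{1+\eps}{x^2}+F,\qquad
\ddot R=-\frac{M}{1+\eps}\Big(\frac1{r_{13}^2}+\frac{\eps}{r_{23}^2}\Big),\qquad
F=\kappa\eps\Big(\frac1{r_{23}^2}-\frac1{r_{13}^2}\Big).
\end{equation}
The quantity $h=\frac12\dot x^2-(1+\eps)/x$ is finite and continuous at an inner collision, where
\begin{equation}\label{energy}
\E:=\frac H\eps=\frac h{1+\eps}+\kappa(1+\eps)\Big(\frac{P^2}{2M}-\frac1R\Big).
\end{equation}
By homogeneity we take $\E=-1/2$, except when we explicitly rescale.

Let $X=(x+\kappa r_{13})/(1+\kappa)$ be the distance from body $1$ to the centre of mass of the other two. It is $C^1$ through outer collisions, and
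\[
\ddot X=-\frac M{1+\kappa}\Big(\frac1{x^2}+\frac\kappa{r_{13}^2}\Big)\le-\frac c{X^2}
\]
for some $c>0$. Likewise $R$ is $C^1$ through inner collisions, and $\ddot R\le-c/R^2$. Hence:
\begin{itemize}
\item[(C)] if an orbit has no inner (resp.\ outer) collision on $[0,\infty)$, then $X$ (resp.\ $R$) increases to $\infty$.
\end{itemize}

\begin{defi}
Let $\Sigma=\{(R,P):R>0\}$ be the surface of inner collisions. The map $f$ sends a point of $\Sigma$ to the next inner collision, when there is one. The \emph{type} of the point is the number of outer collisions in between. We set
\[
L=\log R,\qquad p=P\sqrt R,\qquad \iota(R,P)=(R,-P).
\]
\end{defi}

The map $f$ is injective and preserves $dR\wedge dP$. Time reversal gives $f^{-1}=\iota f\iota$. The quantity $p$ is invariant under rescaling.

In the \emph{limit problem} $\eps=0$, both $x\le R$ solve $\ddot r=-1/r^2$, and they collide elastically with mass ratio $\kappa$. We write $f_0$ for its return map. With $e=\frac12P^2-1/R$ we have $h+\kappa e=\E$.

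Consider an outer collision at a position $r>0$. Let $V$ be the velocity of the centre of mass and $u$ the relative speed. The velocity of body $3$ changes from $V-\frac u{1+\kappa}$ to $V+\frac u{1+\kappa}$, and
\[
\E=(1+\kappa)\Big(\frac{V^2}2-\frac1r\Big)+\frac{\kappa u^2}{2(1+\kappa)}.
\]
The values $e^-$ and $e^+$ of $e$ before and after the collision therefore satisfy
\begin{equation}\label{kick}
e^-+e^+=\frac{1-\kappa}{(1+\kappa)^2}\,u^2+\frac{2\E}{1+\kappa}.
\end{equation}
Starting from an inner collision, we have $u>0$ at the first outer collision, since otherwise both bodies would follow the same Kepler solution. After it, $R-x$ is convex and increasing until the next inner collision. So the type is $0$ or $1$.

\begin{defi}
An initial condition $(R,P,h)$ at an inner collision is \emph{regular} if, in the limit problem, body $2$ returns to $0$ at a time when $R>0$. Otherwise it is \emph{singular}.
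\end{defi}

If $\E<0$, body $2$ always returns to $0$. Indeed, suppose $h\ge0$, so that $e<0$. Before an outer collision, this forces one to occur. Just after an outer collision, it gives $|\dot x|>|P|$ and $\dot x<P$, so $\dot x<0$. Thus a point of $\Sigma$ is singular exactly when both bodies reach $0$ together, with no outer collision before.

\begin{lem}\label{lem:conv}
\begin{enumerate}
\item[(a)] Near a regular initial condition and for small $\eps$, the next inner collision exists and the type is that of the limit problem. The map from $(R,P,h)$ to its next value converges in $C^2$ as $\eps\to0$. For type $0$, the positions converge uniformly along the step.
\item[(b)] Let $z_*\in\Sigma$ be singular. If $(z,\eps)\to(z_*,0)$ and $f(z)$ is defined, then $R(fz)\to0$. If $z\to z_*$ through regular points, then $P(f_0z)\to-\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Away from outer collisions, put $x=w^2$ and $dt=x\,d\tau$. Then
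\begin{equation}\label{LC}
w''=\tfrac12hw+\tfrac12w^3F,\qquad h'=2ww'F,\qquad 2w'^2=1+\eps+hw^2 .
\end{equation}
Together with the equation for $R$, this system is analytic in all variables and in $\eps$, including at $\eps=0$. It is transverse to $w=0$.

Near an outer collision, use $X$ and $y=r_{23}$. They satisfy $\ddot X=a$ and $\ddot y=-(1+\kappa)\eps/y^2+b$, where $a,b$ are analytic in $(X,y,\eps)$ near $y=0$. Let $k=\frac12\dot y^2-(1+\kappa)\eps/y$. On the incoming and outgoing legs we take $y$ as independent variable:
\[
\frac{dk}{dy}=b,\qquad
\frac d{dy}(X,\dot X)=\mp\frac{(\dot X,a)}{\sqrt{2k+2(1+\kappa)\eps/y}} .
\]
Here $k$ is close to $u^2/2>0$. The right-hand sides, and their derivatives in $(X,\dot X,k)$, are therefore bounded uniformly in $y$ and $\eps$. They converge as $\eps\to0$ for each $y>0$. By dominated convergence and Gronwall's inequality, the transition maps between $y=0$ and a small fixed $y=y_0$ converge in $C^2$. The regularized continuation keeps $X,\dot X,k$ continuous at $y=0$, and for $\eps=0$ this is the elastic collision. Composing the transition maps proves (a).

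(b) Fix $N$ large. Shortly before the limit orbit of $z_*$ reaches $0$, we have $X<1/N$ and both velocities are less than $-N$. The same holds at that time for $(z,\eps)$ near $(z_*,0)$. By concavity, $X$ then decreases until the next inner collision, where $X=\kappa R/(1+\kappa)$. This proves the first claim.

For $\eps=0$, both velocities decrease in free flight. At an outer collision, $\dot x^2-P^2=2(h-e)$ is bounded, so $u=O(1/N)$. Hence $P(f_0z)\le-N+O(1/N)$.
\end{proof}

\begin{lem}\label{lem:far}
For $R$ large, $|p|\le2$ and $\eps\ge0$ small, the type is $0$ and
\[
f(L,p)=(L,p)+R^{-3/2}\,\Phi(R^{-1/2},p,\eps),
\]
where $\Phi$ is analytic near $\{0\}\times[-2,2]\times\{0\}$. The return time is analytic in the same variables, and equals $2\pi$ at $R=\infty$, $\eps=0$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{Lp}
\dot L=R^{-3/2}p,\qquad \dot p=R^{-3/2}\big(\tfrac12p^2-R^2|\ddot R|\big).
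\end{equation}
The functions $F$ and $R^2|\ddot R|$, and the initial value of $h$ given by \eqref{energy}, are analytic in $(R^{-1/2},p,w,\eps)$ up to $R=\infty$. At $R=\infty$, $\eps=0$, equation \eqref{LC} is a harmonic oscillator with $h=-1/2$, and $w$ returns transversally to $0$ at $t=2\pi$. The claim follows by integrating \eqref{Lp}.
\end{proof}

\section{Orbit Bounding}\label{sec:bound}

Until Section~\ref{sec:last} we assume $\kappa\in I$. We may count $\kappa$ among the parameters in each compactness argument, so the choices below are uniform in $\kappa$.

\begin{lem}\label{lem:deep}
There are $r_0,\theta>0$ such that, for all small $\eps\ge0$, every point with $R\le r_0$ and $-\sqrt2-\theta\le p\le1$ has type $1$ and satisfies $p(fz)>\sqrt2+\theta$.
\end{lem}

\begin{proof}
Rescale so that $R=1$. Then $P=p$, and the energy becomes $\E\in[-r_0/2,0)$. Consider the limit problem with $\E=0$ and $p\in[-\sqrt2,1]$. We have $e\le0$ and $h=-\kappa e\ge0$. So body $2$ does not turn back, while body $3$ eventually falls, and an outer collision occurs.

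Since $\kappa<1$, formula \eqref{kick} gives $e^+>0$, and hence $h^+<0$. Just after the collision, $P>\dot x$ and $|P|>|\dot x|$, so $P>0$. Body $2$ then returns to $0$, and at that time $p>\sqrt2$. These initial conditions are regular and form a compact set. We conclude by Lemma~\ref{lem:conv}(a).
\end{proof}

\begin{lem}\label{lem:out}
Fix $p_0>\sqrt2$. For all small $\eps\ge0$, every point with $p\ge p_0$ has type $0$ and satisfies $p(fz)>p_0$. For $\eps>0$ its orbit escapes.
\end{lem}

\begin{proof}
Rescale so that $R=1$ initially. We claim that $r_{23}\ge cR$ until the next inner collision, with $c>0$ independent of the point and of $\eps$. As long as this inequality holds, \eqref{motion} gives $R^2|\ddot R|=1+O(\eps)$. By \eqref{Lp}, both $p$ and $R$ then increase.

Suppose first that $h\le-3$ initially. While $x\le1/2$ and $R\ge1$, we have $r_{23}\ge R/2$ and $0\le F\le4\eps$, so $\ddot x<0$. While $x$ increases, $\dot h=\dot xF$ gives $h\le-3+2\eps$. Therefore $x\le(1+\eps)/(3-2\eps)<1/2$. These bounds persist until $x$ returns to $0$.

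Suppose now that $h\ge-3$. By \eqref{energy} and $\E<0$, the pair $(P,h)$ is close to the compact set
\[
P\ge p_0,\qquad -3\le h\le-\kappa(P^2/2-1).
\]
On this set, the limit problem has $h<0<e$ and $P>0$ at all times. An outer collision would require $\dot x>P>0$, and so $h>e$, which is false. These points are therefore regular of type $0$, and the claim follows from Lemma~\ref{lem:conv}(a).

By iteration, the forward orbit has no outer collision and $R$ increases along it. It escapes by Theorem~\ref{thm:triple} and (C).
\end{proof}

We now fix $A=2/\sqrt{r_0}$ and define
\[
\K=\Big\{R\ge\frac1{2A^2},\ |p|\le2\Big\},\qquad
G=\{z\in\K\text{ regular}:\ P(f_0z)\ge-3A\}.
\]
Write $G=G_0\sqcup G_1$ according to the type in the limit problem. By Lemma~\ref{lem:conv}, both sets are closed. By Lemma~\ref{lem:far}, $G_0$ contains all points of $\K$ with $R$ large. So $G_1$ is compact, and $G_0$ becomes compact when we add the segment $\{R=\infty,\ |p|\le2\}$. For small $\eps$, the map $f$ is defined on $G$, has type $j$ on $G_j$, and satisfies
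\begin{equation}\label{close}
|P(fz)-P(f_0z)|\le A\qquad(z\in G).
\end{equation}
For each such $\eps$, the return time on $G$ is bounded above and below by positive constants.

\section{The First Order Variational Equation}\label{sec:var}

On $\Sigma$ we describe tangent vectors by the column $(\delta e,\sigma)$, where $\sigma=R^2\delta P$.

\begin{lem}\label{lem:matrix}
At a regular point, $Df_0$ equals
\[
\begin{pmatrix}1&0\\S&1\end{pmatrix}\ \text{ for type }0,\qquad
-\begin{pmatrix}1&0\\S_2&1\end{pmatrix}
\begin{pmatrix}1&K\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\S_1&1\end{pmatrix}\ \text{ for type }1 .
\]
Here $S,S_1,S_2$ are the integrals of $2(R+\kappa x)\,dt$ over the free flights, and
\[
K=\frac{2(1-\kappa)u}{(1+\kappa)^2r^2}.
\]
The formulas hold for every $\kappa>0$.
\end{lem}

\begin{proof}
For a solution of $\ddot r=-1/r^2$, a variation at fixed time satisfies
\[
\frac d{dt}(r^2\delta\dot r)=2r\,\delta\Big(\frac{\dot r^2}2-\frac1r\Big).
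\]
Along the orbit, put $\sigma=R^2\delta P-x^2\delta\dot x$. Since $\delta h=-\kappa\,\delta e$, we get $\dot\sigma=2(R+\kappa x)\,\delta e$ in free flight, where $\delta e$ is constant.

At an inner collision, $x^2\delta\dot x$ tends to the variation $\delta t$ of the collision time. The variation of $P$ on the section is $\delta P-\delta t/R^2$. So this $\sigma$ agrees with the one defined on $\Sigma$.

At an outer collision both bodies have the same acceleration, so a shift of the collision time does not change $u$. Hence $r^2\delta u=-\sigma^-=\sigma^+$. Differentiating \eqref{kick} gives $\delta e^+=-\delta e^--K\sigma^-$.
\end{proof}

The form $\sigma\,\delta e$ increases by $S\,\delta e^2$ in a free flight and by $K\sigma^2$ at an outer collision. For type $0$ this increase is degenerate, and would not survive a perturbation. We therefore tilt the form. For $0<\eta\le1/2$, set
\[
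p_0=\sqrt{\frac2{1-\eta}},\qquad
\zeta=e-\frac\eta2P^2=\frac1R\Big(\frac{p^2}{p_0^2}-1\Big),\qquad
Q=R^2\,\delta\zeta\,\delta P=\sigma\,\delta e-\eta\frac P{R^2}\sigma^2 .
\]
The pair $(\zeta,P)$ is a global system of coordinates on $\Sigma$. Norms and second derivatives will be taken in the coordinates $(L,p)$. We put $\varphi=R^{-3/2}$.

\begin{lem}\label{lem:cone}
There is $\eta$ with $p_0\le\sqrt2+\theta$ such that the following holds for all small $\eps$. There are $c,C>0$ such that, at every $z\in G$ and for every tangent vector $v$,
\begin{gather}
Q(Df\,v)-Q(v)\ge c\,\varphi\sqrt R\,|v|^2,\qquad |Q(v)|\le C\sqrt R\,|v|^2,\label{H1}\\
|L(fz)-L(z)|\le C\varphi,\qquad \|(Df)^{\pm1}\|\le \exp(C\varphi),\qquad \|D^2f\|\le C\varphi.\label{H2}
\end{gather}
In the coordinates $(\zeta,P)$, the four entries of $Df$ are positive on $G_0$ and negative on $G_1$.
\end{lem}

\begin{proof}
The bounds \eqref{H2} follow from Lemma~\ref{lem:far} and compactness. Put
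\[
b=\sqrt R\,\delta P=\delta p-\tfrac12p\,\delta L,\qquad a=R\,\delta e=\delta L+pb .
\]
Then $a^2+b^2$ is comparable to $|v|^2$ for bounded $p$, and $Q=\sqrt R\,b(a-\eta pb)$. This gives the second part of \eqref{H1}. Since $\varphi\sqrt R=1/R$, the first part says that
\[
\Delta=R\,(Q\circ Df-Q)
\]
is uniformly positive definite. By Lemmas~\ref{lem:conv} and \ref{lem:far}, $\Delta$ extends continuously to $R=\infty$ and converges uniformly on $G$ as $\eps\to0$. So it is enough to treat $\eps=0$.

On $G_1$ and for $\eta=0$, the form $\Delta$ is positive definite by Lemma~\ref{lem:matrix}, because $K>0$. By compactness this remains true for small $\eta$.

On $G_0$, let $W$ and $W'$ be the values of $P/R^2$ at $z$ and at $f_0z$. Lemma~\ref{lem:matrix} gives
\[
\Delta=\frac SR\,a^2+\eta R^4(W-W')\,b^2-\eta W'\Big(2R^{3/2}S\,ab+\frac{S^2}R\,a^2\Big).
\]
In free flight,
\[
\frac d{dt}\frac P{R^2}=-\frac{1+2p^2}{R^4}<0 .
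\]
So the coefficients $S/R$ and $R^4(W-W')$ are positive. As $R\to\infty$, they tend to $4\pi$ and $2\pi(1+2p^2)$, so they are bounded below. The coefficients $W'R^{3/2}S$ and $W'S^2/R$ are bounded. Hence
\[
\Delta\ge c\,a^2+c\eta\,b^2-C\eta\,(|ab|+a^2),
\]
with constants independent of $\eta$. This is positive definite for small $\eta$.

By \eqref{H1}, $Df$ maps the non-zero vectors of the closed quadrant $\delta\zeta,\delta P\ge0$ into $\{Q>0\}$. Its four entries are therefore non-zero and of one sign. This sign does not depend on $\eps$, by continuity. For $\eps=0$ it is the sign of $\partial P(f_0z)/\partial\zeta$, which is that of the lower left entry in Lemma~\ref{lem:matrix}.
\end{proof}

\section{Crossing Curves}

We fix $\eta$ as in Lemma~\ref{lem:cone}, and take $\eps$ small enough for all the lemmas. Define the following subsets of $\Sigma$:
\begin{gather*}
E^\pm=\{\pm p\ge p_0\},\qquad Z=\{R\le r_0,\ -p_0\le p\le1\},\\
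B=\{-A^2\le\zeta\le0,\ |P|\le A\},\qquad \partial^-B=B\cap\big(\{\zeta=-A^2\}\cup\{P=-A\}\big).
\end{gather*}
The point $(\zeta,P)=(0,0)$ corresponds to $R=\infty$ and is not in $B$. Note that $E^\pm=\{\zeta\ge0,\ \pm P>0\}$.

We have $1/R=\frac12(1-\eta)P^2-\zeta$. It follows that $B\subset\K$. It also follows that, in the region $\zeta\le0$,
\begin{itemize}
\item $R\le r_0$ if $\zeta\le-A^2$ or $|P|\ge A$;
\item $|p|\le1$ if $\zeta\le-A^2$ and $|P|\le A$.
\end{itemize}
Therefore
\begin{equation}\label{cover}
\Sigma=B\cup E^+\cup E^-\cup Z\cup\iota Z,\qquad \partial^-B\subset Z .
\end{equation}
Lemmas~\ref{lem:deep} and \ref{lem:out}, together with time reversal, give
\begin{equation}\label{exit}
f(E^+\cup Z)\subset\{p>p_0\},\qquad f^{-1}(E^-\cup\iota Z)\subset\{p<-p_0\}.
\end{equation}
In particular, no point of $B$ has its image in $E^-\cup\iota Z$.

\begin{lem}\label{lem:good}
For small $\eps$, if $z\in B$ and $f(z)\in B$, then $z\in G$.
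\end{lem}

\begin{proof}
Otherwise there are counterexamples $z_n\notin G$ with $\eps_n\to0$. The values $R(z_n)$ are bounded, so we may assume $z_n\to z_*\in\K$. If $z_*$ is singular, then $R(fz_n)\to0$ by Lemma~\ref{lem:conv}(b). If $z_*$ is regular, then $P(f_0z_n)<-3A$, and so $P(fz_n)<-A$ for large $n$. In both cases $f(z_n)\notin B$.
\end{proof}

For $j=0,1$ we define the closed sets
\[
\widehat D_j=\{z\in B\cap G_j:\ P(fz)\ge-A\},\qquad D_j=\{z\in\widehat D_j:\ f(z)\in B\}.
\]
By Lemma~\ref{lem:good}, $D_0\cup D_1$ is exactly the set of points of $B$ whose image is in $B$.

\begin{defi}
A piecewise smooth path is \emph{increasing} if $\zeta$ and $P$ are non-decreasing along it. A \emph{crossing curve} is a smooth increasing path in $B$, with non-vanishing velocity, that goes from $\partial^-B$ to $E^+$.
\end{defi}

\begin{lem}\label{lem:cross}
\begin{enumerate}
\item[(a)] Along an increasing path in $B$, the points of $\widehat D_1$ form an initial segment, and those of $\widehat D_0$ form a final segment. Either segment may be empty.
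\item[(b)] If $\gamma$ is a crossing curve, then $\gamma\cap D_j$ is an arc for $j=0,1$. Its image under $f$ is a crossing curve, up to orientation.
\end{enumerate}
\end{lem}

\begin{proof}
(a) At a point of $\widehat D_j$ we have $P(f_0z)\ge-2A$ by \eqref{close}. So all nearby points of $B$ lie in $G_j$. By Lemma~\ref{lem:cone}, $P\circ f$ does not decrease when we move forward in $G_0$ or backward in $G_1$. Since $\widehat D_j$ is closed, we cannot leave it in that direction.

(b) By Lemmas~\ref{lem:deep} and \ref{lem:out}, used for both $\eps$ and $0$, the curve starts in $\widehat D_1$ and ends in $\widehat D_0$. Both endpoints have their images in $E^+$. By (a), $\gamma$ meets these two sets in disjoint closed arcs. At the other end of each arc we have $P\circ f=-A$, since otherwise the arc could be extended.

The image of each arc is thus a path from $\{P=-A\}$ to $E^+$, along which $\zeta$ and $P$ strictly increase. This path avoids $E^-\cup\iota Z$. So it starts with $-A^2<\zeta<0$, it satisfies $P<A$ as long as $\zeta\le0$, and it reaches $\zeta=0$ with $P>0$. After that it is outside $B$.
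\end{proof}

\section{The Second Order Variational Equation}\label{sec:second}

\begin{lem}\label{lem:dist}
Let $\gamma$ be a crossing curve. There is $C_\gamma$ such that, whenever $f^k\gamma(t)\in G$ for $0\le k\le m$ and $f^m\gamma(t)\in G_1$,
\[
|(f^m\gamma)''(t)|\le C_\gamma\,|(f^m\gamma)'(t)|^2 .
\]
\end{lem}

\begin{proof}
Constants may depend on $\gamma$, but not on $m$ or $t$. Let $z_k=f^k\gamma(t)$ and $v_k=(f^k\gamma)'(t)$. Let $R_k,\varphi_k$ be the values of $R,\varphi$ at $z_k$. We may assume $m\ge1$. We have $Q(v_0)\ge0$, and $Q(v_k)$ increases with $k$. We first show that
\begin{equation}\label{inside}
Q(v_k)\ge c\sqrt{R_k}\,|v_k|^2\qquad(1\le k\le m).
\end{equation}
Let $c_1>0$ be the minimum of $\varphi$ on $\gamma$. Take the largest $j<k$ with $\varphi_j+\dots+\varphi_{k-1}\ge c_1$. This sum is at most $c_1+\max_{\K}\varphi$. By \eqref{H2}, $R_i$ and $|v_i|$ are therefore comparable to $R_k$ and $|v_k|$ for $j\le i\le k$. Summing \eqref{H1} over $j\le i<k$ gives \eqref{inside}.

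Next, \eqref{H1} gives $Q(v_{k+1})\ge(1+c\varphi_k)Q(v_k)$. Also, $R_k$ is bounded below, and $R_m$ is bounded above because $G_1$ is compact. With \eqref{inside} and $|v_0|\le C|v_1|$, we obtain
\[
|v_k|\le C\exp\big(-c(\varphi_k+\dots+\varphi_{m-1})\big)\,|v_m|\qquad(0\le k<m).
\]
Since the $\varphi_k$ are bounded, comparison with $\int_0^\infty\exp(-cs)\,ds$ gives
\begin{equation}\label{sum}
\sum_{k<m}\varphi_k|v_k|\le C|v_m| .
\end{equation}

In the linear coordinates $(R\,\delta\zeta,\sqrt R\,\delta P)$, the matrix $Df^{m-k}(z_k)$ has entries of one sign. By \eqref{inside}, the two coordinates of $v_k$ have the same sign and are comparable to $|v_k|$. Hence
\[
\|Df^{m-k}(z_k)\|\le C\,|v_m|/|v_k|\qquad(1\le k\le m).
\]
The solution of the second order variational equation is
\[
(f^m\gamma)''=Df^m(z_0)\,\gamma''+\sum_{k<m}Df^{m-k-1}(z_{k+1})\,D^2f(z_k)(v_k,v_k).
\]
By \eqref{H2}, its norm is at most $C|v_m|\big(1+\sum_{k<m}\varphi_k|v_k|\big)$. We conclude with \eqref{sum} and $|v_m|\ge c$.
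\end{proof}

Let $\Lambda^+$ be the set of points whose forward iterates all exist and lie in $B$. It is closed in $\Sigma$. Each of its points has a sequence of types $s_0,s_1,\dots\in\{0,1\}$.

\begin{lem}\label{lem:null}
The set $\Lambda^+$ has area zero.
\end{lem}

\begin{proof}
\emph{Points with infinitely many types $1$.} Let $\gamma$ be a crossing curve. For a word $w$ of length $m\ge0$ in $\{0,1\}$, let $J_w$ be the set of $t$ such that $f^k\gamma(t)\in D_{w_k}$ for $0\le k<m$. By Lemma~\ref{lem:cross}, $J_w$ is an interval and $f^m\gamma(J_w)$ is a crossing curve. Let $\widehat J_w\subset J_w$ be the subinterval that is sent into $\widehat D_1$. It contains $J_{w1}$.

The arc $f^m\gamma(\widehat J_w)$ is monotone and lies in the compact set $\widehat D_1$, so its length is bounded. By Lemma~\ref{lem:dist}, the ratio between any two values of $|(f^m\gamma)'|$ on $\widehat J_w$ is bounded independently of $w$.

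This arc joins $\partial^-B$ to $D_1$. These two compact sets are disjoint by \eqref{cover} and \eqref{exit}. So a piece of the arc of length at least $c>0$ lies outside $D_1$. There is therefore $\lambda<1$, independent of $w$, with
\[
|J_{w1}|\le\lambda\,|\widehat J_w| .
\]
The intervals $\widehat J_{w10^k}$, $k\ge0$, are disjoint subsets of $J_{w1}$. Let $N_n$ be the sum of $|\widehat J_w|$ over all words with exactly $n$ ones. Then $N_0\le|J_\emptyset|$ and $N_{n+1}\le\lambda N_n$. For every $n$, the points under consideration are covered by the intervals counted in $N_n$. So they have length zero on $\gamma$.

Every interior point of $B$ has a neighbourhood smoothly foliated by arcs of crossing curves. By Fubini's theorem, these points have area zero.

\emph{Points with finitely many types $1$.} Since $f$ preserves area, it is enough to consider the set $\mathcal P\subset\Lambda^+$ where all types are $0$. By (C), $R$ increases to infinity along these orbits. So $\mathcal P$ is covered by the sets
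\[
\mathcal P_r=\{z\in\mathcal P:\ R(z)\le r<R(fz)\},\qquad r\in\mathbb Q_{>0},
\]
and the forward images of $\mathcal P_r$ are pairwise disjoint.

For large $\rho$, Lemma~\ref{lem:far} shows that each of these orbits has at least $c\rho^{3/2}$ iterates in $\{\rho\le R\le2\rho,\ |p|\le2\}$. This region has area $O(\sqrt\rho)$ for $dR\wedge dP$. Hence the area of $\mathcal P_r$ is $O(1/\rho)$ for all large $\rho$, and so it is zero.
\end{proof}

\section{Proofs of Theorems~\ref{thm:escape} and \ref{thm:coding}}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
Take an orbit that is defined for all $t\ge0$ and does not escape. By (C), it meets $\Sigma$ at infinitely many points $z_0,z_1,\dots$. None of them is in $E^+\cup Z$, by Lemmas~\ref{lem:deep} and \ref{lem:out}.

They cannot all be in $E^-$. Indeed, a step ending in $E^-$ has type $0$, so (C) would then give $P\ge0$. Thus some $z_k$ is not in $E^-$. By \eqref{exit}, no later point is in $E^-\cup\iota Z$. By \eqref{cover}, $z_{k+1}\in\Lambda^+$.

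The orbits that meet $\Lambda^+$ form a null set by Lemma~\ref{lem:null}. With Theorem~\ref{thm:triple} and time reversal, this proves the first statement.

Let $\mathcal S$ be the union of the forward orbits of the points of $\Lambda^+$. It is null. It is also closed, because $\Lambda^+$ is closed and forward invariant, the return time is bounded on it, and steps that start far away stay far away. A forward recurrent orbit does not escape, so it eventually stays in $\mathcal S$. By recurrence it is contained in $\mathcal S$.

Suppose that the non-wandering set contains a non-empty open set. By Baire's theorem, forward recurrent points are dense in this open set. It is then contained in $\mathcal S$, which is impossible. Since the non-wandering set is closed, it is nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coding}]
By (C), a trapped orbit has infinitely many collisions of each kind in both directions of time. By \eqref{cover} and \eqref{exit}, all its points on $\Sigma$ lie in $B\cap\{\zeta<0\}$. So its types $(s_k)_{k\in\mathbb Z}$ are $0$ or $1$, with infinitely many ones in both directions.

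Conversely, an orbit in $B$ with such a sequence of types is defined for all time. It returns to the compact set $G_1$ infinitely often in both directions, so it is trapped. Sequences of this kind with $s_0=1$ correspond bijectively to sequences of positive integers $(n_k)$, the gaps between consecutive ones. It remains to show that each sequence $(s_k)$ occurs exactly once.

\emph{Existence.} The segment $\{P=A/2\}$ of $B$ is a crossing curve. By Lemma~\ref{lem:cross}, for each $N$ there is an orbit segment in $B$ with types $s_{-N},\dots,s_N$. Its point of index $0$ lies in the compact set $D_1$. The map $f$ is continuous on the closed sets $D_j$, and $f^{-1}$ is continuous on the closed sets $f(D_j)=\iota D_j$. So any limit of these points has the required orbit.

\emph{Uniqueness.} Suppose that $z\ne z'$ have the same types. After exchanging them, and applying $\iota$ if necessary, we may assume $\zeta(z)\le\zeta(z')$ and $P(z)\le P(z')$.

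Every point of the rectangle spanned by $z$ and $z'$ in the coordinates $(\zeta,P)$ lies on an increasing path in $B$ from $z$ to $z'$. By Lemma~\ref{lem:cross}(a), the whole rectangle lies in one set $\widehat D_j$. By Lemma~\ref{lem:cone}, it is mapped into the rectangle spanned by $f(z)$ and $f(z')$. This second rectangle lies in $B$ and has positive area, and $f(z),f(z')$ are again joined by an increasing path. By induction, it is contained in $\Lambda^+$. This contradicts Lemma~\ref{lem:null}.

\emph{Boundedness.} If the gaps $n_k$ are bounded, then \eqref{H2} and the compactness of $G_1$ bound $R$ along the orbit. If the orbit is bounded, then $\ddot R\le-c<0$ bounds the time between consecutive outer collisions. As the return time is bounded below, the gaps are bounded.

\emph{Hyperbolicity.} A periodic orbit is trapped. By Lemma~\ref{lem:cone}, its monodromy matrix has four non-zero entries of one sign. Its determinant is $1$, so the product of its diagonal entries exceeds $1$. Its trace therefore exceeds $2$ in absolute value.
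\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $z_*$ be the hyperbolic fixed point whose types are all $1$. Let $z$ be a point whose sequence of types contains exactly one $0$. By compactness of $D_1$ and uniqueness, $f^kz\to z_*$ as $k\to\pm\infty$.

Since $Q$ strictly increases, it is positive on the tangent at $z$ to the unstable manifold of $z_*$, and negative on the tangent to the stable manifold. So $z$ is a transverse homoclinic point. An analytic function invariant under a planar map with such a point is constant near it \cite[Ch.~III]{Mo}. The result follows because the energy level is connected.
\end{proof}

\section{Remaining Cases and Conclusion}\label{sec:last}

We now let $\kappa$ cross the value $1$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $\kappa=1$, an outer collision in the limit problem exchanges the two velocities. At $(R,P)=(4,0)$ we have $h=e=-1/4$, and the two bodies follow the same Kepler orbit half a period apart. This point is therefore a fixed point of $f_0$ of type $1$.

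By Lemma~\ref{lem:matrix}, the trace of $Df_0$ at a fixed point of type $1$ is
\[
-2-K(S_1+S_2).
\]
It equals $-2$ for $\kappa=1$, so the fixed point persists for $\kappa$ near $1$. The factor $1-\kappa$ in $K$ shows that, on some interval $(1,\kappa_1)$, the trace lies in $(-2,2)$ and is strictly increasing.

By Lemma~\ref{lem:conv}(a), for small $\eps>0$ the map $f$ has an elliptic fixed point for every $\kappa\in J$. Its trace is a non-constant analytic function of $\kappa$, so its rotation number is Diophantine for almost every $\kappa$. R\"ussmann \cite{Ru} proved that an elliptic fixed point of a real analytic area-preserving map is Lyapunov stable when its rotation number is Diophantine. All nearby orbits are then bounded.
\end{proof}

Several cases remain open. Our proof does not give an explicit value of $\eps_0$, and it is not uniform as $m_3/m_2$ tends to $0$ or $1$. For the masses of Theorem~\ref{thm:sharp}, Herman's question has a negative answer in the collinear problem, while Kolmogorov's conjecture is undecided. Collinear orbits form a null set in the planar and spatial problems, so our results do not settle either question there.

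With four or more bodies on the line, Wojtkowski's form is still available in the limit problem. But two light bodies can then bind to each other during a long excursion, and Lemma~\ref{lem:deep} no longer forces an escape when they return. This is the case that an extension to $n$ bodies would have to treat.

\end{document}
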